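# The strong Onsager conjecture in Hölder spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct weak solutions of the three-dimensional incompressible Euler equations that are Hölder continuous with every exponent below 1/3 and have both a prescribed kinetic energy and a prescribed smooth local dissipation. In particular, there are solutions of this regularity that satisfy the local energy inequality and strictly dissipate energy. The best previous Hölder range for such solutions was $\beta<1/7$. We also prove an h-principle and non-uniqueness in this class.

## 1. Introduction

Let $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. We consider weak solutions of
$$\partial_tv+\operatorname{div}(v\otimes v)+\nabla p=0,\qquad \operatorname{div}v=0\tag{1.1}$$
on $\mathbb T^3\times[0,T]$. The local dissipation of a solution is the distribution $\Pi$ defined by
$$\partial_t\frac{|v|^2}{2}+\operatorname{div}\Big(\Big(\frac{|v|^2}{2}+p\Big)v\Big)=-\Pi.\tag{1.2}$$
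The *local energy inequality* is the condition $\Pi\ge0$. It holds for strong $L^3$ inviscid limits of suitable Navier–Stokes solutions. If $v\in C^\beta$ with $\beta>1/3$, then $\Pi=0$ [CET, DR]. The *strong Onsager conjecture* [I3, DK] asserts that for each $\beta<1/3$ there is a $C^\beta$ solution with $\Pi\geq0$ that loses energy.

Write $C^{1/3-}=\bigcap_{\beta<1/3}C^\beta(\mathbb T^3\times[0,T])$.

### Previous results

* Isett [I1] constructed non-conservative $C^\beta$ solutions for each $\beta<1/3$. Buckmaster, De Lellis, Székelyhidi and Vicol [BDSV] prescribed any smooth positive energy profile for each fixed $\beta<1/3$, and proved an h-principle. Isett [I2] found a non-conservative solution in $C^{1/3-}$, without prescribing its energy. None of these works obtains the local energy inequality.
* With the local energy inequality, De Lellis and Székelyhidi [DS1] constructed bounded solutions. Isett [I3] reached $\beta<1/15$, and De Lellis and Kwon [DK] reached $\beta<1/7$. To my knowledge this is the best Hölder range so far; see also the recent account in [MQ].
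* Giri, Kwon and Novack [GKN] proved an $L^3$-based version of the conjecture, in $C_t(B^\beta_{3,\infty}\cap L^{1/(1-3\beta)})$ for $\beta<1/3$. This class gives neither continuity nor boundedness.

### New results

**Theorem 1.** *Let $e:[0,T]\to(0,\infty)$ and $\Pi:\mathbb T^3\times[0,T]\to\mathbb R$ be smooth, with*
$$e'(t)=-2\int_{\mathbb T^3}\Pi(x,t)\,dx.\tag{1.3}$$
*Then (1.1) has a weak solution $v\in C^{1/3-}$ that satisfies (1.2) and $\int|v(x,t)|^2dx=e(t)$ for all $t$. In fact there are uncountably many such solutions that coincide for $0\le t\le T/4$.*

Condition (1.3) is necessary. The choice $\Pi=-e'/2$ recovers the main theorem of [BDSV], now with one solution for all $\beta<1/3$. When $e'<0$, the same choice proves the strong Onsager conjecture. The threshold $1/3$ is optimal. We make no claim about the endpoint space $C^{1/3}$.

A *strict subsolution* is a smooth triple $(v_\star,p_\star,R_\star)$, with $R_\star$ symmetric and positive definite, such that
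$$\partial_tv_\star+\operatorname{div}(v_\star\otimes v_\star+R_\star)+\nabla p_\star=0,\qquad\operatorname{div}v_\star=0.$$

**Theorem 2.** *Let $(v_\star,p_\star,R_\star)$ be a strict subsolution, let $e=\int(|v_\star|^2+\operatorname{tr}R_\star)\,dx$, and let $\Pi$ be smooth and satisfy (1.3). There is a uniformly bounded sequence of weak solutions $v^{(l)}\in C^{1/3-}$, each with energy $e$ and local dissipation $\Pi$, such that*
$$v^{(l)}\rightharpoonup v_\star,\qquad v^{(l)}\otimes v^{(l)}\rightharpoonup v_\star\otimes v_\star+R_\star$$
*in the weak-star topology of $L^\infty(\mathbb T^3)$, uniformly in time.*

### The idea

Normalize the current Reynolds stress to have size 1 and frequency $\lambda$. At the Onsager scaling, one adds a wave $w$ of size 1 and frequency $\lambda N^3$, and renews it at rate about $\lambda N$. This creates a new stress $S$ of size $N^{-2}$. Its work $S:\nabla w$ has size $\lambda N$, and so produces an energy current of size $N^{-2}$. But the next wave has size $N^{-1}$ and can cancel only a current of size $N^{-3}$.

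We make the leading part of $S:\nabla w$ vanish pointwise. To do so we use a single parallel flow that is never switched on or off. We alternately rotate its direction and rearrange its profile in a measure-preserving way. Neither move does work at leading order. Renewing a phase function requires the level curves of the profile to reconnect. Lemma 6 achieves this with a $C^{2-\varepsilon}$ profile, which is enough.

Several ingredients come from earlier work. The relaxed system and the cancellation of currents by cubic terms are from [I3, DK]. Separating directions by fast oscillation in time is due to Cheskidov and Luo [CL], and combining this with the linearized Euler equations is due to Giri and Radu [GR]. Our kernel estimate for material derivatives follows an idea of [I4]. The first step of the iteration uses the Mikado flows of [DaS]. Changes of topology under non-Lipschitz transport appear, for a different purpose, in [ACM].

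## 2. The relaxed system

We use the conventions $(\nabla v)^{ik}=\partial_kv^i$ and $(\operatorname{div}S)^i=\partial_kS^{ik}$. The operator $\Delta^{-1}$ annihilates constants. The operator
$$\mathcal Ru=\nabla\Delta^{-1}u+(\nabla\Delta^{-1}u)^T-\tfrac12(\mathrm{Id}+\nabla^2\Delta^{-1})\operatorname{div}\Delta^{-1}u$$
of [DS2] is symmetric and trace free, and $\operatorname{div}\mathcal Ru=u-\int u$.

For divergence-free $v$, symmetric $R$ and a vector field $\varphi$, put $D_t=\partial_t+v\cdot\nabla$ and
$$\begin{aligned}
\mathcal M(v,p,R)&=\partial_tv+\operatorname{div}(v\otimes v+R)+\nabla p,\\
\mathcal E(v,R,\varphi)&=\tfrac12D_t\operatorname{tr}R+R:\nabla v+\operatorname{div}\varphi,\\
\mathcal K(v,R)&=\int(|v|^2+\operatorname{tr}R)\,dx.
\end{aligned}$$
Then
$$v\cdot\mathcal M+\mathcal E=\partial_t\frac{|v|^2+\operatorname{tr}R}{2}+\operatorname{div}\Big[\Big(\frac{|v|^2+\operatorname{tr}R}{2}+p\Big)v+Rv+\varphi\Big].\tag{2.1}$$
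A *relaxed solution with data $(\Pi,e)$* is a smooth tuple $(v,p,R,\varphi)$ with $\operatorname{div}v=0$, $\mathcal M=0$, $\mathcal E=-\Pi$ and $\mathcal K=e$.

**Lemma 3.** *Let $\operatorname{div}u=0$, let $\tilde R$ be symmetric, and set*
$$Q=\tilde R+u\otimes u-R,\qquad J=\tilde\varphi-\varphi+\big(\tfrac12\operatorname{tr}\tilde R+\tfrac12|u|^2+\varpi\big)u+\tilde Ru.$$
*Then*
$$\mathfrak m:=\mathcal M(v+u,p+\varpi,\tilde R)-\mathcal M(v,p,R)=D_tu+u\cdot\nabla v+\operatorname{div}Q+\nabla\varpi,\tag{2.2}$$
$$\mathcal E(v+u,\tilde R,\tilde\varphi)-\mathcal E(v,R,\varphi)+u\cdot\mathfrak m=\tfrac12D_t\operatorname{tr}Q+Q:\nabla v+\operatorname{div}J-u\cdot\operatorname{div}R.\tag{2.3}$$

*Proof.* Expanding gives (2.2). Taking its scalar product with $u$ gives
$$u\cdot\mathfrak m=\tfrac12D_t|u|^2+u\otimes u:\nabla v+\operatorname{div}\big((\tfrac12|u|^2+\varpi)u+\tilde Ru\big)-\tilde R:\nabla u-u\cdot\operatorname{div}R.$$
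Adding the difference of the two $\mathcal E$'s gives (2.3). ∎

Identities (2.1)–(2.3) remain true when $\partial_t,\partial_i$ are replaced by any commuting derivations.

**Standing data.** Fix the data of Theorem 2. We extend them to $[-r_0,T+r_0]$ for some $0<r_0<\min(1/50,T/4)$. To do this, extend the subsolution smoothly, keeping $v_\star$ divergence free with constant mean, and subtract $\mathcal R\mathcal M$ from $R_\star$. Positivity persists if $r_0$ is small. Define $e$ by the same formula, and extend $\Pi$ so that (1.3) holds. By (2.1) and (1.3), the field
$$\varphi_\star=-\nabla\Delta^{-1}\big(\mathcal E(v_\star,R_\star,0)+\Pi\big)$$
completes the subsolution to a relaxed solution with data $(\Pi,e)$.

## 3. A Gevrey calculus

We propagate Gevrey bounds, so that no derivatives are lost in the iteration. A function is *Gevrey* if $|\partial^\gamma g|\le C^{|\gamma|+1}(|\gamma|!)^2$. There are Gevrey cutoff functions.

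Let $N$ be a large parameter and put $L=\log N$. A *frame* is a finite list of smooth vector fields $X_i$, not necessarily commuting. We write $F=\mathcal O(a)$ in this frame if
$$|X_{i_1}\cdots X_{i_l}F|\le a\,L^{C(l+1)}(l!)^2\qquad\text{for all }l\ge0\text{ and all }i_1,\dots,i_l.$$
Here, and in the notation $\lesssim$, constants may depend on the standing data and on the fixed numbers $\varepsilon,n$ introduced below. They do not depend on $l$, on $N$, on the other parameters, or on the current iterate.

**Lemma 4.**

(a) *If $F=\mathcal O(a)$ and $F'=\mathcal O(a')$, then $X_iF=\mathcal O(a)$ and $FF'=\mathcal O(aa')$.*

(b) *Let $Y_j=\sum_ic_{ji}X_i$ with $c_{ji}=\mathcal O(1)$ in $(X_i)$. Then $F=\mathcal O(a)$ in $(X_i)$ implies $F=\mathcal O(a)$ in $(Y_j)$.*

(c) *Let $F$ be vector valued with $X_iF=\mathcal O(1)$ for all $i$. If $g=\mathcal O(a)$ on the range of $F$ in the coordinate frame, then $g\circ F=\mathcal O(a)$.*

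(d) *Consider the frame $X_0=G^{-1}D_t$, $X_i=\Lambda^{-1}\partial_i$, where $1\le\Lambda\le N^C$, $\operatorname{div}v=0$ and $\nabla v=\mathcal O(G)$. The spatial mean and the operators $\partial^\gamma\Delta^{-1}$, $|\gamma|\le2$, preserve $\mathcal O(a)$. This remains true if we adjoin to the frame the derivative in a parameter on which $v$ does not depend.*

*Proof.* Part (a) follows from Leibniz' rule and $(l+1)^2\le4^l$.

(b) Expand $Y_{j_1}\cdots Y_{j_l}F$. There are $C^l$ choices of the fields $X_i$. For each choice, $l$ derivatives are distributed among $F$ and $l$ coefficients. There are at most $4^l$ lists of multiplicities $(k_0,\dots,k_l)$, and each occurs at most $l!/\prod k_i!$ times. The corresponding terms are bounded by $aL^{C(2l+1)}\prod(k_i!)^2$. Since $\prod k_i!\le l!$, the claim follows. This argument is pointwise.

(c) Apply (b) on the product space, with new variable $y$, to $g(y)$ and the fields $X_i+(X_iF)\cdot\nabla_y$. These fields are tangent to the graph $y=F$.

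(d) The mean commutes with the frame because $\operatorname{div}v=0$. The periodic Green function is analytic away from $0$, and near $0$ it equals $-1/(4\pi|x|)$ plus an analytic function. A dyadic Gevrey partition of unity therefore gives
$$\Delta^{-1}F(x)=\sum_{j\ge0}4^{-j}\int K_j(h)F(x+2^{-j}h)\,dh,\tag{3.1}$$
where the $K_j$ are uniformly Gevrey and supported in a fixed ball.

We claim that, for such a kernel $K$, the map $F\mapsto\int K(h)F(x+rh)\,dh$ preserves $\mathcal O(a)$ uniformly in $r>0$. Put
$$u=\frac{v(x+rh)-v(x)}{Gr},\qquad \tilde X_0=X_0+u\cdot\nabla_h,\qquad \tilde X_i=X_i\quad(i\ne0).$$
Since $\operatorname{div}_hu=0$, each $X_i$ passes under the integral as $\tilde X_i$. Also $\tilde X_i[F(x+rh)]=(X_iF)(x+rh)$. By (a) and (c), it suffices to show that $u=\mathcal O(1)$ in $(\tilde X_i)$ for bounded $h$.

For a word $X^{\mathbf i}$ we have $|\tilde X^{\mathbf i}u|\le G^{-1}|h|\,\|\nabla X^{\mathbf i}v\|_\infty$. Introduce a variable $\zeta$ with $|\zeta|\le1$, and put $\hat X_0=X_0+G^{-1}(\zeta\cdot\nabla v)\cdot\nabla_\zeta$ and $\hat X_i=X_i$ for $i\neq0$. Then
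$$\zeta\cdot\nabla X^{\mathbf i}v=\hat X^{\mathbf i}(\zeta\cdot\nabla v).$$
By (b), $\zeta\cdot\nabla v=\mathcal O(G)$ in $(\hat X_i)$. This proves the claim.

For $|\gamma|\le1$, we now sum (3.1) directly. For $|\gamma|=2$, place either both derivatives on the kernel, or one on the kernel and one on $F$. The $j$th term is then $\mathcal O(a\min(1,2^{-j}\Lambda))$, and summation costs a factor $\lesssim L$. ∎

**A mollifier.** Let $\rho$ be radial on $\mathbb R^4$, with $\hat\rho\in C_c^\infty$ equal to 1 near 0. Let $\chi$ be a radial Gevrey cutoff, supported in the ball of radius $r_0$ and equal to 1 near 0. Put $\rho_N(y)=c_NN^4\rho(Ny)\chi(y)$, normalized to have integral 1.

Each moment of $\rho_N$ of positive order decays faster than any power of $N$. Moreover $|\partial^\gamma\rho(y)|\le C_k^{|\gamma|+1}(1+|y|)^{-k}$ for every $k$. Leibniz' rule and Taylor's formula give, for $a\ge0$,
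$$\int|y|^a|\partial^\gamma\rho_N|\le C_a^{|\gamma|+1}N^{|\gamma|-a}(|\gamma|!)^2,\qquad \|g*\rho_N-g\|_\infty\le C_aN^{-a}\|g\|_{C^a}.\tag{3.2}$$

On $[0,T]$ set $\Pi_N=\Pi*\rho_N$ and $e_N=e*\rho_N$, with convolution in $(x,t)$. These satisfy (1.3), and $\Pi_N=\mathcal O(1)$ in the frame $N^{-1}\nabla_{x,t}$. For $N'\ge N$ and any fixed $n$,
$$\Pi_{N'}-\Pi_N,\ \ e_{N'}-e_N=\mathcal O(N^{-n})\quad\text{in the frame }(N')^{-1}\nabla_{x,t}.\tag{3.3}$$
For at most $n$ derivatives, this follows from the second bound in (3.2). For more derivatives, put $n$ of them on the data and use the first bound.

## 4. The inductive proposition

Let $0<\varepsilon\le1/100$, and let $\delta,\lambda,N$ satisfy
$$0<\delta\le1,\qquad \delta^{-3/2}\le\lambda\le N^{3/\varepsilon}.\tag{4.1}$$
Put $\Lambda=\lambda N$ and $G=\delta^{1/2}\Lambda$. Using the frame $(\Lambda^{-1}\nabla,\,G^{-1}D_t)$, define
$$[F]=\sup_{l,\,i_1,\dots,i_l}\frac{\|X_{i_1}\cdots X_{i_l}F\|_\infty}{(l!)^2},\qquad [F]_1=[F]+\lambda^{-1}[\nabla F].$$
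An *$\varepsilon$-state of level $(\delta,\lambda,N)$* is a relaxed solution on $\mathbb T^3\times[0,T]$ with data $(\Pi_N,e_N)$, such that (4.1) holds and
$$[v]_1+[\nabla v]_1\le G,\qquad [R-\delta\,\mathrm{Id}]_1\le N^{-\varepsilon}\delta,\qquad[\varphi]_1\le N^{-\varepsilon}\delta^{3/2}.\tag{4.2}$$
An $\varepsilon$-state is also an $\varepsilon'$-state for every $0<\varepsilon'<\varepsilon$.

**Proposition 5.** *There is $N_*(\varepsilon)$ with the following property. Given an $\varepsilon$-state of level $(\delta,\lambda,N)$ with $N\ge N_*(\varepsilon)$, there is an $\varepsilon$-state $(v',p',R',\varphi')$ of level*
$$\delta'=\delta N^{-2+4\varepsilon},\qquad\lambda'=\lambda N^3,\qquad N'=N^{1+\varepsilon},$$
*with $\|v'-v\|_\infty\le\delta^{1/2}N^\varepsilon$. For fixed parameters and data, the map from the old state to the new one is local in $t$ and continuous in $C^\infty$.*

The new parameters satisfy (4.1) by direct substitution. From now on we write $M=N^\varepsilon$.

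## 5. Building blocks

Brackets $\langle\cdot\rangle$ denote the average in a periodic variable $\theta$.

### 5.1 Reconnection without work

**Lemma 6.** *Let $1<m<2$. There are a function $f^0(s,\theta)$ and a planar vector field $\sigma^0(s,\theta)$ on $[0,1]\times\mathbb T^2$ with the following properties.*

1. *Every $s$-derivative of $f^0$ is bounded in $C^{1,m-1}_\theta$, and every $s$-derivative of $\sigma^0$ is bounded in $C^{m-1}_\theta$.*
2. *$\partial_sf^0+\operatorname{div}_\theta\sigma^0=0$ in distributions, and $\sigma^0\cdot\nabla_\theta f^0=0$.*
3. *Under $\theta\mapsto-\theta$, the function $f^0$ is even and $\sigma^0$ is odd.*
4. *$\langle f^0\rangle=0$, $\langle(f^0)^2\rangle=1$ and $\langle(f^0)^3\rangle=m_3$, where $m_3$ is a nonzero constant.*
5. *For a smooth $f_*$, we have $f^0=f_*(\theta_1)$ near $s=0$ and $f^0=f_*(\theta_2)$ near $s=1$. Near both ends $\sigma^0=0$.*

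*Proof.* By rescaling, we may work with period $2\pi$. We construct a smooth Hamiltonian motion on the quotient of the torus by $\theta\mapsto-\theta$, using special charts at two branch points.

*The charts.* Define an odd increasing diffeomorphism $\vartheta(\omega)$ of $\mathbb R$ by
$$\vartheta+\tfrac{m-1}{2}\sin2\vartheta=2\omega.$$
Then $\vartheta(\omega+\pi/2)=\vartheta(\omega)+\pi$ and $\vartheta(\pi/4)=\pi/2$. In polar coordinates $(y_1,y_2)=(r\cos\omega,r\sin\omega)$, put
$$\Psi=(\Psi_1,\Psi_2)=(r^m\cos\vartheta,\ r^{2-m}\sin\vartheta).$$
This map induces a homeomorphism $\mathbb R^2/\{\pm1\}\to\mathbb R^2$. Away from 0 it is smooth, and
$$d\Psi_1\wedge d\Psi_2=r\big(1+(m-1)\cos2\vartheta\big)\vartheta'\,dr\wedge d\omega=2\,dy_1\wedge dy_2.\tag{5.1}$$
The function $\Psi_1$ has the sign of $y_1^2-y_2^2$. Moreover,
$$\partial_{y_1}\Psi_1=r^{m-1}(m\cos\vartheta\cos\omega+\vartheta'\sin\vartheta\sin\omega)>0\qquad\text{for }|\omega|<\pi/4.\tag{5.2}$$

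Remove $(0,0)$ and $(\pi,\pi)$ from the torus, and let $\Sigma$ be the quotient of the rest by $\theta\mapsto-\theta$. At the remaining fixed points $P_1=(0,\pi)$ and $P_2=(\pi,0)$, use $\Psi(\theta-P_i)$ as a chart. Then $\Sigma$ is a smooth surface. By (5.1), $d\theta_1\wedge d\theta_2$ is a smooth nondegenerate area form on it.

*A family of curves.* Call a function *symmetric* if it is even in each $\theta_i$ and changes sign under translation by $(\pi,\pi)$.

The zero set of $\cos\theta_1+\cos\theta_2$ consists of two diagonal circles crossing at $P_1$ and $P_2$. Using the same radial cutoff at both points, glue this function to $-\Psi_1$ near $P_1$ and to $\Psi_1$ near $P_2$. The resulting function $H$ is symmetric and has the same signs and zero set. On that set, away from the $P_i$, its gradient is a positive multiple of the original gradient.

Let $Z$ be a small-support radial bump function equal to 1 near $P_1$, minus its translate centred at $P_2$. Near $P_1$ and $P_2$ we have $H+\tau Z=\mp(\Psi_1-\tau)$. Hence, for $\tau_0$ small and $|\tau|\le\tau_0$, the function $H+\tau Z$ is smooth on $\Sigma$ and has 0 as a regular value.

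The function $H+\tau_0Z$ is positive on $\theta_1=0$ and negative on $\theta_1=\pi$. Its $\theta_1$-derivative is negative at each of its zeros in $0<\theta_1<\pi$. Near the $P_i$ this follows from (5.2) and symmetry. Elsewhere it follows by compactness from the case $\tau=0$, after decreasing $\tau_0$. The zero set is therefore $\{\cos\theta_1=\eta(\theta_2)\}$, where $\eta$ is smooth and symmetric and $|\eta|<1$. Exchanging $\theta_1$ and $\theta_2$ preserves $H$ and reverses $Z$.

Join the following functions successively by linear interpolation:
$$\cos\theta_1,\quad \cos\theta_1-\eta(\theta_2),\quad H+\tau_0Z,\quad H-\tau_0Z,\quad \cos\theta_2-\eta(\theta_1),\quad\cos\theta_2.$$
Parametrize this path smoothly by $s\in[0,1]$, pausing at each vertex, and call it $H_s$. On the second and fourth segments we interpolate between functions with the same signs and the same regular zero set.

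Each $H_s$ is symmetric, and its zero set avoids the two removed points. The zero set meets $P_1,P_2$ only in the middle segment. Near the zero sets, $H_s$ is smooth on $[0,1]\times\Sigma$ and has nonzero differential along $\Sigma$.

It follows that, for $|c|\le c_0$ with $c_0$ small, the sets $\{H_s=c\}\subset\Sigma$ form a smooth family of compact curves. Each is a single circle, since this is true at $s=0$. We take $c_0$ so small that $|H_s(P_i)|\le c_0$ occurs only inside the middle segment.

*Preserving area.* Let $\mathcal A_s(c)$ be the normalized area of $\{H_s<c\}$. Symmetry gives $\mathcal A_s(0)=1/2$. For $|c|\le c_0$, this function is smooth in $(s,c)$ and $\partial_c\mathcal A_s>0$.

Put $u=\mathcal A_s(H_s)-1/2$. On a band $\{|u|<c_1\}$, with $c_1$ independent of $s$, the function $u$ is smooth on $[0,1]\times\Sigma$. For $|y|<c_1$, the set $\{u<y\}$ has area $1/2+y$ for every $s$. Differentiating this area in $s$ shows that $\partial_su$ has zero time average on each orbit of the Hamiltonian field $\nabla^\perp u$.

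Let $\phi_\tau$ be the flow of this field on $\Sigma$, and let $\tau_*$ be the period of the orbit. The function
$$h=-\frac1{\tau_*}\int_0^{\tau_*}\tau\,(\partial_su)\circ\phi_\tau\,d\tau$$
is smooth on the band, and integration by parts gives $\nabla^\perp u\cdot\nabla h=-\partial_su$.

Choose $g\in C_c^\infty(-c_1,c_1)$ with $\int g=0$, $\int g^2=1$ and $\int g^3\ne0$. On the torus define
$$f^0=g(u),\qquad \sigma^0=h\nabla^\perp f^0,$$
both extended by zero outside the band. Properties 3–5 follow from the construction. Property 2 holds away from the $P_i$. It then holds in distributions on the whole torus because $\sigma^0$ is bounded.

*Regularity.* Only the points $P_i$ need attention. Near such a point, $f^0$ is a smooth function of $(s,\Psi_1)$. The function $\Psi_1$ is homogeneous of degree $m$, so it is $C^{1,m-1}$. Each $s$-derivative of $\sigma^0$ has the form $b(s,\Psi)\nabla^\perp\Psi_1$ with $b$ smooth. Since $|\nabla\Psi|\lesssim r^{-1}$, this is bounded by $Cr^{m-1}$ and its gradient by $Cr^{m-2}$. Property 1 follows. ∎

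### 5.2 A loop of directions

Let $s\in\mathbb R/3\mathbb Z$, and write $\langle\cdot\rangle_s$ for the average in $s$. Indices $j$ are taken modulo 3, and $\mathbf e_j$ is the standard basis. Put $s_0=1/20$ and
$$I_j=[j-1-s_0,\ j+s_0],\qquad V(s)=\{a\in\mathbb R^3:\ a^j=0\text{ whenever }s\in I_j\}.$$
The $j$th phase will be used only when $s\in I_j$. A superscript $\circ$ denotes the trace-free part of a matrix.

**Lemma 7.** *There is a Gevrey loop $a_0(s)\in V(s)$ with*
$$|a_0|^2=3,\qquad\langle a_0\rangle_s=0,\qquad\langle a_0\otimes a_0\rangle_s=\mathrm{Id}.$$
*Moreover, the linear map*
$$\mathcal Db=\Big(a_0\cdot b,\ \ \langle a_0\otimes b+b\otimes a_0\rangle_s^\circ,\ \ \tfrac{m_3}{2}\langle3b+2(a_0\cdot b)a_0\rangle_s\Big),$$
*defined on loops $b(s)\in V(s)$, has a right inverse $\mathcal B$. It acts on triples $c=(c_1(s),c_2,c_3)$ consisting of a scalar function, a symmetric trace-free matrix and a vector. It is built from $s$-averages and multiplication by fixed Gevrey functions.*

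*Proof.* Take a Gevrey function $\tilde\alpha$ that vanishes on $[-s_0,s_0]$ and satisfies $\tilde\alpha(s+1/8)=\tilde\alpha(s)+\pi/4$. Put $\alpha=\tilde\alpha$ on $[0,5/8]$ and $\alpha=5\pi/2-\tilde\alpha$ on $[5/8,1]$. Then $\alpha$ is Gevrey, equals $0$ on $[0,s_0]$, and equals $\pi/2$ on $[1-s_0,1]$.

The integrals of $e^{i\tilde\alpha}$ and $e^{2i\tilde\alpha}$ over $[0,1]$ vanish, and the reflection only exchanges sine and cosine. Hence
$$\int_0^1(\cos\alpha+\sin\alpha)\,ds=\int_0^1\cos\alpha\sin\alpha\,ds=0.$$
The loop
$$a_0(j-1+s)=\sqrt3\,\big(\cos\alpha(s)\,\mathbf e_{j+1}+\sin\alpha(s)\,\mathbf e_{j+2}\big),\qquad 0\le s\le1,$$
has the stated properties.

Consider Gevrey loops $b(s)\in V(s)$ with $b\perp a_0$, supported in the intervals $(j-1+s_0,j-s_0)$. On these loops the last two components of $\mathcal D$ are onto. Otherwise there is a nonzero pair $(B,\xi)$, with $B$ symmetric and trace free, such that $\langle(2Ba_0+\xi)\cdot b\rangle_s=0$ for all such $b$. Then $Ba\cdot a+\xi\cdot a$ is constant on an arc of each circle $\{|a|^2=3,\ a^j=0\}$, and hence on the whole circle. Its odd part gives $\xi=0$. Its even part shows that $B$ is a multiple of the identity, so $B=0$. This is a contradiction.

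Define $\mathcal Bc$ as $c_1a_0/3$ plus the linear combination of eight fixed such loops that corrects the last two components. ∎

### 5.3 The smooth profile

Take $m=2-\varepsilon$ and $\theta\in\mathbb T^3$. On $[j-1+s_0/2,\,j-s_0/2]$, set $f^0=f_*(\theta_j)$ and $\sigma^0=0$. On $[j-s_0/2,\,j+s_0/2]$, insert Lemma 6 in the variables $(\theta_j,\theta_{j+1})$, rescaling $s$ and $\sigma^0$ accordingly. Convolving in $(s,\theta)$, define
$$f=f^0*\rho_N,\qquad\sigma=\sigma^0*\rho_N.$$
Then $f$ is even in $\theta$, $\sigma$ is odd, $\langle f\rangle=0$, and
$$\partial_sf+\operatorname{div}_\theta\sigma=0.\tag{5.3}$$
Since $r_0<s_0/2$, both are independent of $\theta_j$ when $s\notin I_j$.

**Lemma 8.** *In the frame $N^{-1}\nabla_{s,\theta}$,*
$$f,\ \partial_sf,\ \nabla_\theta f,\ \sigma=\mathcal O(1),\qquad \nabla^2_\theta f,\ \nabla_\theta\sigma=\mathcal O(M),$$
$$\sigma\cdot\nabla_\theta f=\mathcal O(M/N),\qquad \langle f^2\rangle-1,\ \ \langle f^3\rangle-m_3=\mathcal O(N^{-3}).$$

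*Proof.* The $\mathcal O(1)$ bounds follow from (3.2). If $g\in C^{1-\varepsilon}_{s,\theta}$, then (3.2) also gives
$$\nabla_{s,\theta}(g*\rho_N)=\mathcal O(M),\qquad |g*\rho_N-g|\lesssim M/N.$$
Apply this to $\sigma^0$ and $\nabla_\theta f^0$. Since their scalar product vanishes, $|\sigma\cdot\nabla_\theta f|\lesssim M/N$. The first derivatives of $\sigma\cdot\nabla_\theta f$ are $\mathcal O(M)$. Together these give $\sigma\cdot\nabla_\theta f=\mathcal O(M/N)$.

For $l=2,3$ let $q(s)=\langle f^l-(f^0)^l\rangle$. Up to an error $\lesssim N^{-2m}\le N^{-3}$, this equals
$$l\int\rho_N(y)\big(\Theta(y)-\Theta(0)\big)dy,\qquad \Theta(y)=\big\langle f^0(s,\cdot)^{l-1}\,f^0((s,\cdot)-y)\big\rangle.$$
Both factors lie in $C^{1,m-1}_\theta\subset H^{3/2}_\theta$ and are smooth in $s$. By Plancherel's theorem, $\Theta$ is bounded in $C^3$. Hence $|q|\lesssim N^{-3}$.

Also $q'''=\mathcal O(1)$, because $\partial_s^if=\mathcal O(1)$ for $i\le3$. Interpolation bounds $q'$ and $q''$ by $L^CN^{-2}$ and $L^CN^{-1}$. Thus $q=\mathcal O(N^{-3})$. ∎

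## 6. Proof of Proposition 5

Apply the Euler scaling $v\mapsto\delta^{-1/2}v(x,\delta^{-1/2}t)$. It multiplies $p,R,e$ by $\delta^{-1}$ and $\varphi,\Pi$ by $\delta^{-3/2}$. We keep the same names for the rescaled objects. Then (4.2) holds with $1$ in place of $\delta$ and $\Lambda$ in place of $G$. Put
$$\mu=M\Lambda=M\lambda N,\qquad \nu=\lceil\lambda N^3\rceil,\qquad\kappa=\delta'/\delta=M^4N^{-2}.$$
Replace $R$ by $R-\kappa\,\mathrm{Id}$. This leaves $\mathcal M$ and $\mathcal E$ unchanged and gives $\mathcal K=e_N-3\kappa$.

Let $n$ be a large integer. We call $F$ *negligible*, and write $F\equiv0$, if $F=\mathcal O(N^{C_0}M^{-n})$ in the frame under discussion, where $C_0$ depends only on $\varepsilon$ and not on $n$. By (4.1), all our parameters are bounded by such powers $N^{C_0}$. Only finitely many exponents $C_0$ occur below. We fix $n=n(\varepsilon)$ so that every negligible term that occurs, and its gradient, is $\mathcal O(N^{-3})$. We then take $N$ large.

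### Step 1. Making the stress rank one

We construct $\bar v=v+z$, a pressure $\bar p$, a vector field $A$ and a map $\Phi=x+\psi$, with $\psi$ periodic. The field $z$ will be divergence free with zero spatial mean. Write
$$\bar D_t=\partial_t+\bar v\cdot\nabla,\qquad\bar\varphi=\tfrac{m_3}{2}|A|^2A.$$
In the frame $(\mu^{-1}\nabla,\mu^{-1}\bar D_t)$ we will have
$$z,\ A,\ |A|^{-2},\ \nabla\Phi,\ (\nabla\Phi)^{-1}=\mathcal O(1),\qquad\nabla A,\ \nabla^2\Phi=\mathcal O(\lambda),\qquad \bar v,\ \nabla\bar v=\mathcal O(\Lambda),\tag{6.1}$$
$$\mathcal M(\bar v,\bar p,A\otimes A)\equiv0,\qquad\mathcal E(\bar v,A\otimes A,\bar\varphi)\equiv-\Pi_N,\qquad\mathcal K(\bar v,A\otimes A)\equiv e_N-3\kappa.\tag{6.2}$$
There will also be a negligible vector field $\varrho$ such that
$$A\cdot\nabla\Phi^j=0\quad\text{and}\quad\bar D_t\Phi^j=\varrho^j\qquad\text{whenever }\mu t\in I_j.\tag{6.3}$$

**Operators.** We first treat $s$ as an independent variable. We replace $\partial_t$ by $\partial_t+\mu\partial_s$ in the equations, while $D_t$ still denotes $\partial_t+v\cdot\nabla$. We use the frame $(\Lambda^{-1}\nabla,\Lambda^{-1}D_t,\partial_s)$.

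Write $F=\mathcal O^1(a)$ if $F=\mathcal O(a)$ and $\nabla F=\mathcal O(\lambda a)$. By hypothesis,
$$\Lambda^{-1}v,\ \Lambda^{-1}\nabla v=\mathcal O^1(1),\qquad R-\mathrm{Id},\ \varphi=\mathcal O^1(M^{-1}).$$

Let $\mathcal IF$ be the $s$-primitive of $F-\langle F\rangle_s$ with zero $s$-mean. Let $\mathcal I_jF=\chi_j(s)\int_j^sF$, where $\chi_j$ is a Gevrey cutoff equal to 1 on $I_j$ and supported in a slightly larger arc. For a matrix field $B$ put
$$\mathcal PB=\Delta^{-1}\partial_i\partial_kB^{ik},\qquad(\mathcal TB)^{ik}=\Delta^{-1}\partial_l(\partial_kB^{il}-\partial_iB^{kl}).$$
Then $\mathcal TB$ is antisymmetric and $\operatorname{div}B=\operatorname{div}\mathcal TB+\nabla\mathcal PB$.

For an antisymmetric matrix field $Y$, put
$$z=\Lambda^{-1}\operatorname{div}Y,\qquad\mathcal LY=\Lambda^{-1}\big(D_tY-Y(\nabla v)^T+(\nabla v)Y\big).$$
Differentiating, and using $\operatorname{div}v=0$ and antisymmetry, gives
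$$\operatorname{div}z=0,\qquad\operatorname{div}\mathcal LY=D_tz+z\cdot\nabla v.\tag{6.4}$$

By Lemma 4, the classes $\mathcal O^1$ are multiplicative and are preserved by
$$\Lambda^{-1}\nabla,\quad\Lambda^{-1}D_t,\quad\langle\cdot\rangle_s,\quad\mathcal I,\quad\mathcal I_j,\quad\mathcal B,\quad\mathcal P,\quad\mathcal T,\quad\mathcal L.$$
For $\Lambda^{-1}D_t$ we use $\partial_iD_t=D_t\partial_i+\partial_iv\cdot\nabla$.

**The system.** The unknowns are an antisymmetric matrix $Y$, a scalar $k$, a vector $\psi$, and a triple $c$ as in Lemma 7 that depends also on $(x,t)$. Define $z$ as above, and set
$$A=\operatorname{adj}(\mathrm{Id}+\nabla\psi)\,(a_0+\mathcal Bc),\qquad Q=A\otimes A+z\otimes z-R,\qquad\varpi=-\mathcal P(Q+\mathcal LY),$$
$$J=\bar\varphi-\varphi+\big(\tfrac12|A|^2+\tfrac12|z|^2+\varpi\big)z+(A\cdot z)A.$$
Here $\operatorname{adj}$ is the adjugate matrix. We solve the following system up to negligible errors:
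$$\begin{aligned}
Y&=-M^{-1}\mathcal I\mathcal T(Q+\mathcal LY),\\
k&=-\mu^{-1}\mathcal I\big(D_tk+Q:\nabla v+\operatorname{div}J-z\cdot\operatorname{div}R\big),\\
\psi^j&=-\mu^{-1}\mathcal I_j\big((D_t+z\cdot\nabla)\psi^j+v^j+z^j\big),
\end{aligned}\tag{6.5}$$
$$\mathcal C:=\big(\tfrac12\operatorname{tr}Q-k,\ \langle Q\rangle_s^\circ,\ \langle J\rangle_s\big)=0.\tag{6.6}$$
Adjoin to (6.5) the gradient of its last line,
$$\nabla\psi^j=-\mu^{-1}\mathcal I_j\big((D_t+z\cdot\nabla)\nabla\psi^j+(\nabla v+\nabla z)^T(\mathbf e_j+\nabla\psi^j)\big).$$
With $U=(Y,k,\psi,\nabla\psi)$, these equations have the form $U=M^{-1}\mathcal F(U,c)$. The map $\mathcal F$ is a finite sum of multilinear expressions, including constant terms. Each sends arguments of sizes $\mathcal O^1(a_1),\dots,\mathcal O^1(a_l)$ to $\mathcal O^1(a_1\cdots a_l)$.

The map $\mathcal G(U,c)=c-\mathcal C$ has the same structure. When $U=0$, $R=\mathrm{Id}$ and $\varphi=0$, Lemma 7 shows that $\mathcal C$ has no constant term and has linear part $\mathcal D\mathcal Bc=c$. Hence each term of $\mathcal G$ contains either a factor from $U$, $R-\mathrm{Id}$, $\varphi$, or at least two factors $c$.

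Starting from $(U_0,c_0)=0$, define
$$U_{i+1}=M^{-1}\mathcal F(U_i,c_i),\qquad c_{i+1}=\mathcal G(U_{i+1},c_i).$$
The fourth component of $U_i$ remains the gradient of the third. By induction, for $0\le i\le n$,
$$U_{i+1}-U_i,\quad c_{i+1}-c_i=\mathcal O^1(M^{-i-1}).$$
Indeed, the difference for $U$ gains the explicit factor $M^{-1}$. In the difference for $c$, each term contains either the new difference for $U$, or the old difference for $c$ times a factor $\mathcal O^1(M^{-1})$.

Take $(U,c)=(U_n,c_n)=\mathcal O^1(M^{-1})$. Then (6.5) and (6.6) hold up to negligible errors.

**Verification.** The functions $Y,z,k$ have zero $s$-mean. So (6.6) gives
$$\langle Q\rangle_s\equiv0,\qquad\langle J\rangle_s\equiv0,\qquad\tfrac12\operatorname{tr}Q\equiv k.$$
Since $v$ and $R$ do not depend on $s$, both arguments of $\mathcal I$ in (6.5) have negligible $s$-mean. Differentiating (6.5) in $s$ and using (6.4), we obtain
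$$(\mu\partial_s+D_t)z+z\cdot\nabla v+\operatorname{div}Q+\nabla\varpi=\operatorname{div}\big(M\partial_sY+\mathcal T(Q+\mathcal LY)\big)\equiv0,$$
$$\tfrac12(\mu\partial_s+D_t)\operatorname{tr}Q+Q:\nabla v+\operatorname{div}J-z\cdot\operatorname{div}R\equiv0.$$
Lemma 3 now gives the first two relations in (6.2), with $\bar p=p+\varpi$.

The change of $\mathcal K$ is $h(t,s)=\int(2v\cdot z+\operatorname{tr}Q)\,dx=\mathcal O(\Lambda)$. It satisfies $\langle h\rangle_s\equiv0$, and (2.1) gives $(\partial_t+\mu\partial_s)h\equiv0$. Hence $h\equiv-M^{-1}\mathcal I\Lambda^{-1}\partial_th$. Iterating this $n$ times gives $h\equiv0$, which is the third relation.

The last line of (6.5) gives the transport relation in (6.3), with $\varrho=\mu\partial_s(\psi_n-\psi_{n+1})$. The orthogonality relation follows from
$$(\nabla\Phi)A=\det(\nabla\Phi)\,(a_0+\mathcal Bc)\in V(s).$$
Since $A-a_0$ and $\nabla\Phi-\mathrm{Id}$ are $\mathcal O^1(M^{-1})$, Lemma 4(c) gives (6.1).

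Finally set $s=\mu t$. The field $\mu^{-1}\bar D_t$ then acts as $\partial_s+\mu^{-1}(D_t+z\cdot\nabla)$. Lemma 4(b) transfers all the estimates to the stated frame.

### Step 2. Adding the wave

**Profiles.** A *profile* is a smooth function of $(x,t,\theta)$ with $\theta\in\mathbb T^3$. We will eventually evaluate profiles at $\theta=\nu\Phi$. We regard $f$ and $\sigma$ as profiles by setting $s=\mu t$. The symbols $\nabla$, $\operatorname{div}$ and $\bar D_t$ act with $\theta$ fixed. We use the frame
$$\big(\mu^{-1}\nabla,\ \ (\mu N)^{-1}\bar D_t,\ \ N^{-1}\nabla_\theta\big).\tag{6.7}$$
The estimates of Step 1 and Lemma 8 hold in this frame.

We also have $\Pi_N=\mathcal O(\lambda)$. This follows from Lemma 4(c) with inner map $(Nx,N\delta^{-1/2}t)$, using $\bar v=\mathcal O(\Lambda)$ and $\delta^{-3/2}\le\lambda$.

Write $F=\mathcal O_j(a)$ if $\partial_\theta^\gamma F=\mathcal O(a)$ for all $|\gamma|\le j$. The frame commutes with translations in $\theta$. Thus (3.1), used in the variable $\theta$, shows that $\Delta_\theta^{-1}$ maps $\mathcal O_j(a)$ to $\mathcal O_{j+2}(a)$.

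Put $\nabla^\sharp=(\nabla\Phi)^T\nabla_\theta$. Under evaluation, the space and time derivatives correspond to the commuting derivations
$$\boldsymbol\nabla=\nabla+\nu\nabla^\sharp,\qquad\boldsymbol\partial_t=\partial_t+\nu\,\partial_t\Phi\cdot\nabla_\theta.$$
Write $\operatorname{div}^\sharp$ and $\mathbf{div}$ for the associated divergences. For profiles, $\mathcal M$ and $\mathcal E$ are formed with the bold derivatives. These derivatives commute with $\langle\cdot\rangle$.

A profile is *adapted* if it is independent of $\theta_j$ whenever $\mu t\notin I_j$. All profiles in this step are adapted. By (6.3), on adapted profiles we have
$$A\cdot\nabla^\sharp=0,\qquad\boldsymbol\partial_t+\bar v\cdot\boldsymbol\nabla=\bar D_t+\nu\varrho\cdot\nabla_\theta.\tag{6.8}$$

**Inverting the divergence.** Let $E=(\nabla\Phi)^{-1}$ and $\Gamma=EE^T$. If $\langle F\rangle=0$, put $u=\Delta_\theta^{-1}F$ and
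$$\mathcal R^\sharp F=\begin{cases}\Gamma\nabla^\sharp u&\text{for scalar }F,\\ (\nabla^\sharp u)\Gamma+\Gamma(\nabla^\sharp u)^T-\Gamma\operatorname{div}^\sharp u&\text{for vector }F.\end{cases}$$
The second expression is symmetric. Since $\Gamma:\nabla^\sharp\nabla^\sharp=\Delta_\theta$, we have $\operatorname{div}^\sharp\mathcal R^\sharp F=F$. Set
$$K=-\nu^{-1}\operatorname{div}\mathcal R^\sharp,\qquad\mathcal S=\nu^{-1}\mathcal R^\sharp\sum_{i<n}K^i.$$
Each application of $K$ gains a factor $\mu/\nu\le M^{-1}$. Hence, if $F=\mathcal O(a)$ with $a\le N^{C_0}$ and $\langle F\rangle=0$, then
$$\mathcal SF=\mathcal O_1(a/\nu),\qquad\langle\mathcal SF\rangle=0,\qquad\mathbf{div}\,\mathcal SF=F-K^nF\equiv F.\tag{6.9}$$

**The wave.** Put $g=\mathcal R^\sharp f=E\nabla_\theta\Delta_\theta^{-1}f$ and
$$w=\nu^{-1}\mathbf{div}(A\otimes g-g\otimes A)=Af+w_c,\qquad w_c=\nu^{-1}\operatorname{div}(A\otimes g-g\otimes A).\tag{6.10}$$
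The second equality uses (6.8). We have $\mathbf{div}\,w=0$ and $\langle w\rangle=0$. Since $\nabla A,\nabla E=\mathcal O(\lambda)$ and $f=\mathcal O_1(1)$,
$$w_c=\mathcal O_2(N^{-3}),\qquad\boldsymbol\nabla w=\nu A\otimes\nabla^\sharp f+\mathcal O_1(\lambda).\tag{6.11}$$
By (6.8), on adapted profiles,
$$w\cdot\boldsymbol\nabla=w\cdot\nabla+\nu w_c\cdot\nabla^\sharp.\tag{6.12}$$
In particular $w\cdot\boldsymbol\nabla w=\mathcal O(\lambda)$.

**The new stress.** Let $B=\bar D_tA+A\cdot\nabla\bar v=\mathcal O(\mu)$. Let $P=\mathrm{Id}-A\otimes A/|A|^2$ be the projection onto $A^\perp$. The energy equation in (6.2) gives
$$A\cdot B\equiv-\Pi_N-\operatorname{div}\bar\varphi=\mathcal O(\lambda),$$
so $B=PB+\mathcal O(\lambda)$.

Also $\bar D_tw_c+w_c\cdot\nabla\bar v=\mathcal O(\mu N^{-2})=\mathcal O(\lambda)$. Therefore the mean-zero profile
$$F=\bar D_tw+w\cdot\nabla\bar v+\mathbf{div}\big(w\otimes w-\langle w\otimes w\rangle\big)$$
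satisfies
$$F=\mu A\,\partial_sf+(PB)f+\mathcal O(\lambda).$$

Define the principal part of the stress by
$$S_0=\frac{\mu}{\nu}\big(A\otimes E\sigma+E\sigma\otimes A\big)-\frac1\nu P\,\mathcal R^\sharp(Bf)\,P.$$
It is symmetric and odd in $\theta$, and it is both $\mathcal O(MN^{-2})$ and $\mathcal O_1(M^2N^{-2})$. By (6.8), $P\nabla^\sharp=\nabla^\sharp$ on adapted profiles. Together with (5.3), this gives
$$\nu\operatorname{div}^\sharp S_0=-\mu A\,\partial_sf-(PB)f.$$
Moreover $\operatorname{div}S_0=\mathcal O(\mu MN^{-2})=\mathcal O(\lambda)$. Thus $F+\mathbf{div}\,S_0$ has zero mean and is $\mathcal O(\lambda)$. Set
$$S=S_0-\mathcal S(F+\mathbf{div}\,S_0)+A\otimes A-\langle w\otimes w\rangle.$$
By (6.9), (6.11) and Lemma 8,
$$S=S_0+\mathcal O_1(N^{-3}).\tag{6.13}$$
The tensor $Q=S+w\otimes w-A\otimes A$ has $\langle Q\rangle=0$. By (2.2), (6.2), (6.8) and (6.9),
$$\mathcal M(\bar v+w,\bar p,S)\equiv0.\tag{6.14}$$

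**The new current.** Up to a negligible term, $\mathcal E(\bar v+w,S,0)+\Pi_N$ equals
$$H=\Pi_N+\tfrac12(\bar D_t+w\cdot\boldsymbol\nabla)\operatorname{tr}S+S:\nabla\bar v+S:\boldsymbol\nabla w.$$
We claim that $H=\mathcal O(M^2\lambda)$.

First, $\bar D_t\operatorname{tr}S=\mathcal O(\mu N\cdot MN^{-2})=\mathcal O(M^2\lambda)$. Next, $\Pi_N$ and $S:\nabla\bar v$ are $\mathcal O(\lambda)$, and so is $w\cdot\boldsymbol\nabla\operatorname{tr}S$ by (6.12). Finally, (6.11) and (6.13) give
$$S:\boldsymbol\nabla w=\nu(S_0A)\cdot\nabla^\sharp f+\mathcal O(\lambda).$$
Using $PA=0$, $A\cdot\nabla^\sharp f=0$ and Lemma 8, we obtain the key cancellation
$$\nu(S_0A)\cdot\nabla^\sharp f=\mu|A|^2\,\sigma\cdot\nabla_\theta f=\mathcal O(\mu M/N)=\mathcal O(M^2\lambda).$$
This proves the claim.

To find $\langle H\rangle$, apply (2.3) with background $(\bar v,A\otimes A,\bar\varphi)$, perturbation $w$, new stress $S$, and $\tilde\varphi=0$, $\varpi=0$. Average in $\theta$. Since $\langle Q\rangle=0$ and $\langle w\rangle=0$, we get
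$$\langle H\rangle\equiv\operatorname{div}\langle J\rangle,\qquad J=\tfrac12|w|^2w-\bar\varphi+\tfrac12(\operatorname{tr}S)w+Sw.$$
Lemma 8 and (6.11) give $\langle\frac12|w|^2w\rangle-\bar\varphi=\mathcal O(N^{-3})$. Also $\langle S_0f\rangle=0$, because $S_0$ is odd and $f$ is even. Hence $\langle J\rangle=\mathcal O(N^{-3})$. Define
$$\varphi^*=-\langle J\rangle-\mathcal S(H-\langle H\rangle).$$
Then
$$\varphi^*=\mathcal O_1(M^2N^{-3}),\qquad\mathcal E(\bar v+w,S,\varphi^*)\equiv-\Pi_N.\tag{6.15}$$

### Step 3. Evaluation and removal of the negligible errors

Evaluate all profiles at $\theta=\nu\Phi$. This is well defined because $\nu$ is an integer. Put $v'=\bar v+w$, $p'=\bar p$ and $D_t'=\partial_t+v'\cdot\nabla$, and use the frame
$$\big((\nu N)^{-1}\nabla,\ \ \nu^{-1}D_t'\big).\tag{6.16}$$
By (6.8) and (6.12), these fields act on adapted profiles as
$$(\nu N)^{-1}\nabla+N^{-1}\nabla^\sharp\qquad\text{and}\qquad\nu^{-1}(\bar D_t+w\cdot\nabla)+\varrho\cdot\nabla_\theta+w_c\cdot\nabla^\sharp.$$
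Both preserve adaptedness. Since $\mu N\le\nu$, both have $\mathcal O(1)$ coefficients relative to (6.7).

By Lemma 4(b), an adapted $\mathcal O(a)$ profile therefore evaluates to an $\mathcal O(a)$ function in the frame (6.16). If the profile is $\mathcal O_1(a)$, the gradient of that function is $\mathcal O(\nu a)$. In particular,
$$v'-v=\mathcal O(1),\qquad v'=\mathcal O(\Lambda),\qquad\nabla v'=\mathcal O(\nu),\qquad\nabla^2v'=\mathcal O(M\nu^2).\tag{6.17}$$
So Lemma 4(d) applies in the frame (6.16).

Let $R^*=S+\kappa\,\mathrm{Id}$. In Step 2 the integrand of $\mathcal K$ changed by $2\bar v\cdot w+\operatorname{tr}Q$. This profile has zero mean, so by (6.9) it is a divergence up to a negligible term. Thus $\mathcal K(v',R^*)\equiv e_N$.

We also have $\Pi_{N'}\equiv\Pi_N$ and $e_{N'}\equiv e_N$ in the frame (6.16). This follows from (3.3) and Lemma 4(c), since $N'(\Lambda+\delta^{-1/2})\le\nu$.

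Both $z$ and $w$ are divergences, so $\int v'=\int v$ is constant in time. Hence $\mathcal M(v',p',R^*)$ has zero spatial mean. Put
$$R'=R^*-\mathcal R\mathcal M(v',p',R^*)+\tfrac13\big(e_{N'}-\mathcal K(v',R^*)\big)\mathrm{Id}.$$
Then $\mathcal M(v',p',R')=0$ and $\mathcal K(v',R')=e_{N'}$ exactly. By (6.14), $R'\equiv R^*$.

By (6.15), the function $\mathcal E(v',R',\varphi^*)+\Pi_{N'}$ is negligible. By (2.1) and (1.3), it has zero spatial mean. Put
$$\varphi'=\varphi^*-\nabla\Delta^{-1}\big(\mathcal E(v',R',\varphi^*)+\Pi_{N'}\big)\equiv\varphi^*.$$
We now have an exact relaxed solution with data $(\Pi_{N'},e_{N'})$.

It remains to check (4.2). In the present units, the new level has
$$\Lambda'=\lambda N^4M,\qquad G'=\kappa^{1/2}\Lambda'=\lambda N^3M^3.$$
Its frame is obtained from (6.16) by multiplying each field by a constant at most $2/M$. For large $N$ this absorbs the factor $L^C$ per derivative. So $F=\mathcal O(a)$ implies $[F]\le L^Ca$ at the new level.

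Since $\nu\le2\lambda'$, the estimates (6.13), (6.15) and (6.17) give
$$[v']_1+[\nabla v']_1\le L^CM^{-2}G',\qquad[R'-\kappa\,\mathrm{Id}]_1\le L^CM^{-2}\kappa,\qquad[\varphi']_1\le L^CM^{-4}\kappa^{3/2}.$$
As $(N')^{-\varepsilon}=M^{-1-\varepsilon}$, these imply (4.2) for large $N$. Also $\|v'-v\|_\infty\le L^C\le M$. Undoing the scaling gives the required state.

The construction consists of finitely many algebraic operations, derivatives, substitutions, and integrations in $x,s,\theta$. It involves no integration in $t$. It is therefore local in $t$ and continuous in $C^\infty$. ∎

## 7. Proofs of the theorems

### 7.1 The initial state

**Lemma 9.** *For all large $N$ there is a $\frac1{100}$-state $(v_0,p_0,R_0,\varphi_0)$ of level $(N^{-1/10},N^2,N)$. As $N\to\infty$, the fields $v_0$ stay uniformly bounded, and $v_0$ and $v_0\otimes v_0$ converge as in Theorem 2.*

*Proof.* Put $\delta=N^{-1/10}$ and $\nu=\lceil N^{1/2}\rceil$. We work on $[-r_0,T+r_0]$, with $D_t=\partial_t+v_\star\cdot\nabla$. Let $\Phi$ solve $D_t\Phi=0$ with $\Phi(x,0)=x$. Define $E$, $\nabla^\sharp$ and $\mathcal R^\sharp$ from this $\Phi$ as before. In this proof $O(\cdot)$ denotes an ordinary sup-norm bound.

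*Mikado profiles.* We use the following decomposition [DaS, §2]. For each compact set of positive definite matrices, there are finitely many $\xi\in\mathbb Z^3\setminus\{0\}$ and smooth functions $\gamma_\xi$ such that $B=\sum\gamma_\xi(B)^2\,\xi\otimes\xi$ on that set.

We add a separate family of six directions $\pm\mathbf e_j$, with amplitudes defined by
$$\gamma_{j,\pm}^3=\frac{C_1\pm((\nabla\Phi)\varphi_\star)^j}{|E\mathbf e_j|^2}.$$
Here $C_1$ is large enough that the numerators are positive. Apply the decomposition to
$$B=\nabla\Phi\,(R_\star-\delta\,\mathrm{Id})(\nabla\Phi)^T-\tau\sum_{j,\pm}\gamma_{j,\pm}^2\,\mathbf e_j\otimes\mathbf e_j.$$
For a fixed small $\tau>0$ and all small $\delta$, these matrices lie in a fixed compact set of positive definite matrices.

Choose pairwise disjoint periodic tubes, one for each direction $\xi$ of either family. In each tube choose a smooth mean-zero function $f_\xi(\theta)$ with $\xi\cdot\nabla_\theta f_\xi=0$. We require $(\langle f_\xi^2\rangle,\langle f_\xi^3\rangle)$ to be $(1,0)$ in the first family and $(\tau,1)$ in the second. This is possible: with the first two moments fixed, the third takes every real value, by concentration and connectedness.

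Then $W=\sum\gamma_\xi f_\xi E\xi$, summed over both families, satisfies
$$\langle W\rangle=0,\qquad\langle W\otimes W\rangle=R_\star-\delta\,\mathrm{Id},\qquad\tfrac12\langle|W|^2W\rangle=\varphi_\star.$$
Moreover, $\operatorname{div}^\sharp$ annihilates $W$, $W\otimes W$ and $|W|^2W$. Applying formula (6.10) to each summand gives a divergence-free, mean-zero field
$$w=(W+\nu^{-1}W_1)(x,t,\nu\Phi),$$
where $W$ and $W_1$ are bounded in every $C^l$, uniformly in $N$.

*A relaxed solution with small errors.* Call a function *oscillatory* if it equals $F(x,t,\nu\Phi)+O(\nu^{-1})$, where $F$ is a uniformly smooth profile with $\langle F\rangle=0$. Such a function equals
$$\nu^{-1}\operatorname{div}\big[(\mathcal R^\sharp F)(x,t,\nu\Phi)\big]+O(\nu^{-1}).$$
Hence it tends weakly-star to zero, uniformly in $t$, and its spatial mean is $O(\nu^{-1})$. By standard elliptic estimates, its images under $\mathcal R$ and $\nabla\Delta^{-1}$ have $C_x^{1/4}$ norm $\lesssim\nu^{-3/4}$.

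Set $\tilde v=v_\star+w$ and $\tilde R=S+r(t)\mathrm{Id}$, where
$$S=-\mathcal R\big(D_tw+w\cdot\nabla v_\star+\operatorname{div}(w\otimes w-R_\star)\big),\qquad 3r=e-\int|\tilde v|^2dx.$$
Then $\mathcal M(\tilde v,p_\star,\tilde R)=0$ and $\mathcal K(\tilde v,\tilde R)=e$. The argument of $\mathcal R$ is oscillatory. So are $\tilde v-v_\star$ and $\tilde v\otimes\tilde v-v_\star\otimes v_\star-R_\star+\delta\,\mathrm{Id}$. Thus
$$\|S\|_{C_x^{1/4}}\lesssim\nu^{-3/4},\qquad\|Sw\|_{C_x^{1/4}}\lesssim\nu^{-1/2},\qquad r=\delta+O(\nu^{-1}).$$

By (2.3), the moment identities and $\operatorname{tr}S=0$,
$$\mathcal E(\tilde v,\tilde R,0)+\Pi=(\text{oscillatory})+\tfrac32r'(t)+S:\nabla v_\star+\operatorname{div}(Sw).$$
This function has zero spatial mean by (2.1) and (1.3). Let $\tilde\varphi$ be $-\nabla\Delta^{-1}$ applied to it. Then $(\tilde v,p_\star,\tilde R,\tilde\varphi)$ is a relaxed solution with data $(\Pi,e)$, and
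$$|\tilde v|\lesssim1,\qquad|\nabla_{x,t}\tilde v|\lesssim N^{1/2},\qquad|\tilde R-\delta\,\mathrm{Id}|+|\tilde\varphi|\lesssim N^{-1/4}.$$

*Smoothing.* On $[0,T]$ put
$$v_0=\tilde v*\rho_N,\qquad p_0=p_\star*\rho_N,\qquad R_0=(\tilde v\otimes\tilde v+\tilde R)*\rho_N-v_0\otimes v_0.$$
Define $\varphi_0$ so that the bracketed flux in (2.1) is the convolution of the previous flux with $\rho_N$. This gives a relaxed solution with data $(\Pi_N,e_N)$. The preceding bounds and (3.2) give
$$|v_0-\tilde v|+|R_0-\delta\,\mathrm{Id}|+|\varphi_0|\lesssim N^{-1/4}.$$

By (3.2), the fields $v_0,R_0,\varphi_0$ are $\mathcal O(1)$ in the frame $N^{-1}\nabla_{x,t}$. By Lemma 4(b), they are also $\mathcal O(1)$ in the frame $N^{-1}(\nabla,\partial_t+v_0\cdot\nabla)$. At the required level we have $\lambda=N^2$, $\Lambda=N^3$ and $G=N^{3-1/20}$. Consequently
$$[v_0]_1+[\nabla v_0]_1\le L^CN,\qquad[R_0-\delta\,\mathrm{Id}]_1+[\varphi_0]_1\lesssim N^{-1/4}.$$
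Since $N^{-1/100}\delta^{3/2}=N^{-4/25}$, the bounds (4.2) hold for large $N$. ∎

### 7.2 Proof of Theorem 2

Start from Lemma 9 with $\varepsilon_0=1/100$ and $N_0\ge N_*(\varepsilon_0)$ large. At stage $q$, apply Proposition 5 with $\varepsilon=\varepsilon_q$. Then set $\varepsilon_{q+1}=\varepsilon_q/2$ if $N_{q+1}\ge N_*(\varepsilon_q/2)$, and $\varepsilon_{q+1}=\varepsilon_q$ otherwise.

The proposition applies at every stage. Moreover $\varepsilon_q\to0$. Indeed, if $\varepsilon_q$ were eventually constant, then $N_q\to\infty$ would force another halving. We may assume $N_*(\varepsilon)\ge1/\varepsilon$, so $N_q\to\infty$ as well.

Let $a_q=\delta_q^{1/2}N_q^{\varepsilon_q}$. Then $\|v_{q+1}-v_q\|_\infty\le a_q$ and $a_{q+1}\le a_q/2$. So $v_q$ converges uniformly to a field $v$, and
$$\|v-v_0\|_\infty\le2a_0=2N_0^{-1/25}.\tag{7.1}$$

Put $\ell_q=\sum_{j<q}\log N_j\ge q\log N_0$. Since $\varepsilon_j\to0$,
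$$\log N_q=\log N_0+\sum_{j<q}\varepsilon_j\log N_j=o(\ell_q).$$
The parameter recursions therefore give
$$a_q=\exp\big((-1+o(1))\ell_q\big),\qquad G_q+G_{q+1}=\exp\big((2+o(1))\ell_q\big).$$
By (4.2), $\|\nabla v_q\|_\infty\le G_q$. Interpolation yields
$$\|v_{q+1}-v_q\|_{C_t^0C_x^\beta}\le\exp\big((3\beta-1+o(1))\ell_q\big).$$
This is summable for every $\beta<1/3$.

The tensors $R_q$ and the currents $\varphi_q$ tend uniformly to zero, and $(\Pi_{N_q},e_{N_q})\to(\Pi,e)$ uniformly. Normalize the pressures to have zero mean. They satisfy $-\Delta p_q=\operatorname{div}\operatorname{div}(v_q\otimes v_q+R_q)$, so they converge in $C_t^0L_x^2$. Passing to the limit in $\mathcal M=0$, in (2.1), and in $\mathcal K=e_{N_q}$ gives (1.1), (1.2) and $\int|v|^2=e$.

A weak solution in $C^0_tC^\beta_x$ belongs to $C^{\beta'}(\mathbb T^3\times[0,T])$ for every $\beta'<\beta$; see [BDSV, §2.2] or [I4]. Hence $v\in C^{1/3-}$.

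Finally let $N_0\to\infty$. Lemma 9 and (7.1) give the required sequence of solutions. ∎

### 7.3 Proof of Theorem 1

Choose a nonzero $\zeta\in C_c^\infty(T/2,T)$ with $|\zeta|<e/3$. For $a\in[0,1]$, consider the strict subsolution
$$v_\star=0,\qquad p_\star=0,\qquad R_\star^a=\tfrac13e(t)\,\mathrm{Id}+a\,\zeta(t)\operatorname{diag}(1,-1,0).$$
Each has energy $e$, so Theorem 2 gives existence.

For non-uniqueness, make the choices in Lemma 9 uniformly in $a$. The threshold $N_*$ depends on the data only through $(\Pi,e)$ and $r_0$, so we can use the same parameter sequences for all $a$. Call the resulting solutions $v^a$.

Here $\Phi=x$. Apart from the convolution in Lemma 9, which has radius $r_0<T/4$, the dependence on $R_\star^a$ is local in time. Hence all the $v^a$ coincide on $[0,T/4]$.

Each iterate depends continuously on $a$, and the iterates converge uniformly in $a$. Thus $a\mapsto v^a$ is continuous into $C^0$. For large $N_0$, the matrix $\int v^a\otimes v^a\,dx$ is uniformly close to $R^a_\star$, so $v^0\ne v^1$. A nonconstant continuous path in $C^0$ has uncountably many values. ∎
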